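\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qa}{\mathbb{Q}^{\mathrm{al}}}
\newcommand{\Ql}{\mathbb{Q}_{\ell}^{\mathrm{al}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\Mot}{\mathsf{Mot}(\mathbb{F})}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
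\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Tate Classes]{Tate Classes on Certain Abelian Varieties over Finitely Generated Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Milne (1999b) showed that the Tate classes on abelian varieties over finite fields are generated by divisor classes and reductions of Hodge classes. In Milne 2001 (Theorem 1.1 and Corollary 1.2) he turned this into a criterion for the Tate conjecture on a given abelian variety. The Hodge classes involved are now known to be algebraic (OpenAI 2026a; see Milne 2026), which settles the conjecture for abelian varieties over finite fields.

Much less is known over function fields. Broe and Jiang (2026) have proved the conjecture in dimension four, using Markman 2025. Jiang (2025) has reduced it, for ordinary abelian varieties, to the Hodge conjecture and an analogue of the Mumford--Tate conjecture. These works compare the monodromy group with the Mumford--Tate group of a single lift. That cannot succeed in general, because monodromy groups in characteristic $p$ can be exceptional (B\"ultel 2005).

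We extend Milne's theorem to all finitely generated fields of characteristic $p$, in every dimension and codimension, for the abelian varieties of \emph{width} at most $\frac12$ (Theorem 1.1). The width is a number between $0$ and $1$ measuring the spread of the slopes, and it is $0$ over finite fields. Nothing is assumed about the monodromy. For these varieties the Hodge conjecture for abelian varieties therefore implies the Tate conjecture (1.2), and, without any hypothesis, the Tate classes have a $\Q$-structure independent of $\ell$ (1.3). We also prove a variational form of the theorem, for which the bound $\frac12$ is best possible (1.4). We construct no new algebraic cycles, so the Tate conjecture itself remains conditional over function fields.

The main step is to construct tensor products of abelian varieties in characteristic $p$ whenever the slopes allow it (2.3). The idea of obtaining tensor constructions from unitary lifts that are definite at most places is B\"ultel's. The lifts we use are modelled on the canonical lifts of Moonen 2004, and twisting by a CM Hodge structure goes back to van Geemen 2001.

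Section 1 contains the statements and Section 2 the proofs. Appendix A fixes notation and records what we use about motives and their deformations, and Appendix B proves a lemma on semisimple groups.

\section{Statements}

Let $k$ be an algebraically closed field of characteristic $p$ with the cardinality of the continuum, so that every finitely generated field of characteristic $p$ embeds in $k$. Let $\F$ be the algebraic closure of $\F_p$ in $k$. For an abelian variety $A$ over $k$ and a prime $\ell\ne p$, let $\mathcal T_\ell(A)\subset\bigoplus_rH^{2r}(A,\Q_\ell(r))$ be the space of \emph{Tate classes}, that is, of classes fixed by the Galois group of some finitely generated field of definition.

A \emph{lift} of an abelian variety $B$ over $k$ is an abelian scheme $\tilde B$ over a complete discrete valuation ring $R$ of characteristic zero with residue field $k$, together with an isogeny $\tilde B_k\to B$. The Hodge classes on the geometric generic fibre of $\tilde B$ are absolutely Hodge (Deligne 1982), and they specialize to the cohomology of $B$. Let
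\[
\cR(B)\subset\bigoplus\nolimits_r H^{2r}(B,\mathbb A_f^p(r))
\]
be the smallest family of graded $\Q$-subalgebras, indexed by the abelian varieties over $k$, that contains the divisor classes and the specializations of Hodge classes and is stable under $f^*$ and $f_*$ for all homomorphisms $f$.

The centre of $\End^0(A)$ decomposes $A[p^\infty]$, up to isogeny, into factors $A[v^\infty]$ indexed by its places $v\mid p$. We define the \emph{width} of $A$ to be
\[
\delta(A)=\max_v\,\bigl(\text{largest slope of }A[v^\infty]-\text{smallest slope of }A[v^\infty]\bigr).
\]
Note that $\delta(A\times B)=\max(\delta(A),\delta(B))$, so the results below apply to powers and products.

\begin{theorem}
If $\delta(A)\le\frac12$, then $\cR(A)\otimes_\Q\Q_\ell\to\mathcal T_\ell(A)$ is an isomorphism for all $\ell\ne p$.
\end{theorem}

\begin{corollary}
The Hodge conjecture for complex abelian varieties implies the Tate conjecture for every abelian variety $A$ over a finitely generated field of characteristic $p$ such that $\delta(A_k)\le\frac12$.
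\end{corollary}

We call a class in $H^{2r}(A,\mathbb A^p_f(r))$ \emph{almost algebraic} (cf.\ Tate 1994) if it extends to a section of the cohomology of a model of $A$ over a finitely generated subring of $k$, and its value at each closed point is the class of an algebraic cycle with coefficients in $\Q$. Its components are then Tate classes.

\begin{corollary}
If $\delta(A)\le\frac12$, then $\cR(A)$ is the space of almost algebraic classes on $A$. In particular, these classes form a $\Q$-structure on $\mathcal T_\ell(A)$ for every $\ell\ne p$.
\end{corollary}

Now identify $k$ with an algebraic closure of $\F((t))$, and let $O$ be the integral closure of $\F[[t]]$ in $k$. An abelian scheme $A$ over $O$ is defined over a finite extension $\F[[t']]$ of $\F[[t]]$, and its two fibres $A_k$ and $A_0$ have the same $\ell$-adic cohomology. An algebraic class on $A_0$ (with coefficients in $\Q$) is \emph{horizontal} if its crystalline class extends to a section of the $F$-isocrystal defined by $A$ over some such $\F[[t']]$. Let $\cS$ be the class of abelian schemes over $O$ with constant Newton polygon.

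\begin{theorem}
\textup{(a)} If $A\in\cS$ and $\delta(A_k)\le\frac12$, then $\cR(A_k)$ is the space of horizontal classes on $A_0$.

\textup{(b)} For every $\varepsilon>0$, there is an $A\in\cS$ with $\delta(A_k)<\frac12+\varepsilon$ and a horizontal class on $A_0$ that is not in the $\Q_\ell$-span of $\cR(A_k)$.
\end{theorem}

\begin{remark}
(a) The variational Tate conjecture over $\F[[t]]$ (cf.\ Morrow 2019) predicts that horizontal classes are algebraic on $A_k$, hence Tate. If so, 1.4(b) shows that Theorem 1.1 fails for every larger bound. Thus 1.4(a) is sharp, while the sharpness of 1.1 is conditional. We do not know whether 1.2, or the second assertion of 1.3, holds for all widths.

(b) The proofs use the two preprints OpenAI 2026a,b, in the form stated in A.1. Corollary 1.2 is independent of them, because its hypothesis implies both.
\end{remark}

\subsection*{Examples}
Abelian varieties defined over $\F$ have width $0$. Every abelian variety with slopes in $[\frac14,\frac34]$ has width at most $\frac12$. In the moduli space of principally polarized abelian varieties of dimension $g=4m$, these form a locus of dimension $3g^2/8$.

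If $A_1$ and $A_2$ have slopes in $[\frac14,\frac34]$ and $E$ is a supersingular elliptic curve, then 2.3 gives an abelian variety $B$ and an isomorphism
\[
H^1(B)\cong H^1(A_1)\otimes H^1(A_2)\otimes H^1(E)(1)
\]
defined by a Tate class.

The construction in the proof of 1.4(b), with $c\le\frac14$, gives abelian varieties of width at most $\frac12$ whose monodromy group has a factor of type $E_6$. Theorem 1.1 applies to them, although no Mumford--Tate group of an abelian variety has such a factor.

\section{Proofs}

We use the notation of Appendix A throughout.

\subsection*{Specialization of Hodge classes}
Let $\gamma$ be the specialization of a Hodge class $h$ on a lift $\tilde B$ of $B$.

\begin{lemma}
The class $\gamma$ is almost algebraic. Hence so is every class in $\cR$.
\end{lemma}

\begin{proof}
We may suppose that $\tilde B_k=B$. Choose a polarization and a level structure prime to $p$ on $\tilde B$, and let $Z$ be the closure of the image of $\Spec R$ in the corresponding fine moduli scheme over $\Z_{(p)}$. Being absolutely Hodge, $h$ is defined over a finite extension of the function field of $Z$. Replace $Z$ by its normalization in that extension, and enlarge $R$ accordingly.

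Then $h$ extends to a section of the $\mathbb A_f^p$-cohomology over $Z$, its de Rham component is horizontal, and its value at each $\Qa$-point is a Hodge class. Since $Z$ is flat, every closed point of its special fibre is the reduction of a $\Qa$-point, and (M4) applies. Finally, $\Spec k\to Z$ factors through a finitely generated subring of $k$.

The second assertion follows because divisor classes are almost algebraic, and almost algebraic classes are stable under products, $f^*$ and $f_*$.
\end{proof}

For statements similar to the next lemma, see Kisin, Madapusi Pera and Shin 2022.

\begin{lemma}
If $B$ extends to an abelian scheme over $O$, then $\gamma$ is a horizontal class on $B_0$.
\end{lemma}

\begin{proof}
As $Z$ is finite over the moduli scheme, $\Spec k\to Z$ extends to $\Spec O$. Let $W=W(\F)$. By de Jong 1996 (6.5), a component of $Z_W$ containing this $O$-point has an alteration $Z'$ that is strictly semistable over a finite extension $W'$ of $W$. The $O$-point lifts to $Z'$, and the complete local ring at its centre is
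\[
\Lambda=W'[[x_1,\dots,x_n]]/(x_1\cdots x_r-\pi),
\]
with $\pi$ a uniformizer of $W'$. The map $\Lambda\to O$ kills $\pi$, so we may suppose that it kills $x_1$. The rigid generic fibre of $\Lambda$ is connected, and it contains a point lying over a $\Qa$-point of $Z$. Applying (M4) there, we find that $\gamma$ is the class of an algebraic cycle $z$ on $B_0$ whose crystalline class corresponds to $h_{\mathrm{dR}}$ at that point.

Let $\Lambda_0=W[[y_1,\dots,y_m]]$ be the universal deformation ring of $B_0[p^\infty]$, and $f\colon\Lambda_0\to\Lambda$ the classifying map. Let $\mathcal E$ be the twisted exterior power of the universal Dieudonn\'e isocrystal that contains $z_{\mathrm{cris}}$. By Dwork's trick, $z_{\mathrm{cris}}$ extends to a horizontal analytic section $s$ of $\mathcal E$ on the open unit polydisc. The horizontal sections $f^*s$ and $h_{\mathrm{dR}}$ agree at one point, so they are equal. In particular, $f^*s$ is bounded.

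Parallel transport in $\mathcal E$ between two points at distance at most $\epsilon<1$ is bounded in terms of $\epsilon$ alone. Indeed, it is integral when $\epsilon\le|p|^2$, by Taylor's formula, and finitely many applications of the Frobenius structure reduce us to that case.

Choose $f'\colon\Lambda_0\to W[[x_2,\dots,x_n]]$ lifting the map to $\Lambda/(x_1)=\F[[x_2,\dots,x_n]]$. Let $a=(a_2,\dots,a_n)$ be a point of the open polydisc with $|a_2\cdots a_r|\ge|\pi|^{1/2}$, and put $a_1=\pi/(a_2\cdots a_r)$. The points $f(a_1,a)$ and $f'(a)$ are at distance at most $|a_1|\le|\pi|^{1/2}$. Hence $f'^*s$ is bounded on the set of such $a$. This set contains all polycircles of radius close to $1$, so the power series $f'^*s$ has bounded coefficients. It is therefore a section of the $F$-isocrystal $f'^*\mathcal E$ over $\F[[x_2,\dots,x_n]]$, and we pull it back to $O$.
\end{proof}

\subsection*{Three groups}
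Let $\cR'\subset\cR$ be the family defined in the same way as $\cR$, but using only the members of $\cS$. Let $\sM$ be the category of motives based on $\cS$ with $\cR'$ as correspondences. By 2.2, the classes in $\cR'$ are horizontal, and so there are faithful tensor functors
\[
\sM\to\sC\to\Mot,
\]
where $\sC$ is the category defined in A.2.

The K\"unneth projectors and the $*$-operator of a polarization are generated by divisor classes (Milne 1999a, \S5). Hence the endomorphism algebras in $\sM$ are stable under the involution that is positive by (M3), and they are semisimple (Kleiman 1968, 3.11). Thus $\sM$ is a semisimple Tannakian category (Jannsen 1992, Lemma 2). By (M2), it contains $\Mot$ as the subcategory of constant objects.

Let $\cG$ and $\cH$ be the groups of $\sC$ and $\sM$ for the fibre functor $\omega$. We have homomorphisms $P\to\cG\to\cH\to P$ whose composite is the identity, and we regard characters of $P$ as characters of $\cH$.

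For $B\in\cS$, consider the identity component of the Zariski closure of the Galois group of a finitely generated field of definition, acting on $H^1(B_k,\Q_\ell)$. Let $\cG_\ell$ be the inverse limit of these groups. Identify $\omega\otimes\Ql$ with $\ell$-adic cohomology. Over $\Ql$, we then have $P\to\cG_\ell\to\cH$. The second map exists by 2.1. The first exists because $B$ has a model over a finitely generated normal subring of $O$, so that a power of the Frobenius of $B_0$ lies in its monodromy group.

A \emph{block} is an irreducible $\cH$-submodule of $\omega(h^1B)$ for some $B\in\cS$. A \emph{twisted block} is the tensor product of a block with a character of $P$. By (D2), the blocks of $B$ are cut out by $\End^0(B)\otimes\Qa$, and so $\delta(B_k)$ is the largest of the numbers $\delta_w(X)$ for $X$ a block of $B$ and $w$ a $p$-adic place of $\Qa$.

\subsection*{Tensor products}

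\begin{proposition}
Let $X_1,\dots,X_r$ be blocks, and let $\chi$ be a character of $P$.

\textup{(a)} The character $\det X_1$ of $\cH$ is a character of $P$.

\textup{(b)} If $X_1\otimes\cdots\otimes X_r\otimes\chi$ has weight $1$ and all its slopes lie in $[0,1]$, then it is a sum of blocks.
\end{proposition}

\begin{proof}
We begin with (b). Choose a CM-field $K\subset\Qa$, Galois over $\Q$, that splits the relevant endomorphism algebras. Then $X_i=h^1(B_i)\otimes_K\Qa$ for some $B_i\in\cS$ with an action of $K$ up to isogeny. Enlarge $K$ so that $p$ splits in an imaginary quadratic subfield, $s_\chi$ factors through $K$, and the local degree $d$ of $K$ at $p$ is a common denominator for the slopes of $\chi$ and the $X_i$. Give $B_i$ a polarization whose Rosati involution induces complex conjugation on $K$ (Kottwitz 1992, 9.2).

Identify $\C$ with an algebraic closure of $W(k)[1/p]$. For a place $v\mid p$ of $K$, let $\Sigma_v$ be the set of the $d$ embeddings $K\to\C$ inducing $v$. Let $S$ be a set of representatives for the pairs $\{v,\bar v\}$. For $v\in S$, let $a_{iv}/d$ and $b_{iv}/d$ be the smallest and largest slopes of $X_i$ at $v$, and let $c_v=d\,s_\chi(v)$. By hypothesis,
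\[
0\le c_v+\sum\nolimits_i a_{iv},\qquad c_v+\sum\nolimits_i b_{iv}\le d .
\]
We can therefore choose
\begin{itemize}
\item[--] pairwise disjoint sets $J_{iv}\subset\Sigma_v$ with $|J_{iv}|=b_{iv}-a_{iv}$;
\item[--] sets $I_{iv}\subset\Sigma_v\smallsetminus J_{iv}$ with $|I_{iv}|=a_{iv}$;
\item[--] a set $I_v\subset\Sigma_v\smallsetminus\bigcup_iJ_{iv}$ with $|I_v|=c_v+\sum_ia_{iv}$.
\end{itemize}

\emph{The lifts.} By the Dieudonn\'e--Manin theorem with coefficients in $K_v$, the group $B_{i,k}[v^\infty]$ is $K_v$-isogenous to a product of $p$-divisible groups of height $d$. Each factor is determined up to $K_v$-isogeny by its dimension $e$, and $a_{iv}\le e\le b_{iv}$. Choose $\Phi$ with $I_{iv}\subset\Phi\subset I_{iv}\cup J_{iv}$ and $|\Phi|=e$. Up to isogeny, the factor lifts to the $v$-part of the $p$-divisible group of an abelian variety with complex multiplication by $K$ whose CM-type meets $\Sigma_v$ in $\Phi$. Lift the $\bar v$-part by duality, using the polarization.

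The theorems of Serre--Tate and Grothendieck now give a lift $\tilde B_i$ of $B_{i,k}$ with its polarization and its action of $K$. Let $V_i=H^1(\tilde B_i(\C),\Q)$. For $\sigma\in\Sigma_v$, the eigenspace $V_{i,\sigma}$ is of type $(1,0)$ if $\sigma\in I_{iv}$, and of type $(0,1)$ if $\sigma\notin I_{iv}\cup J_{iv}$.

\emph{The twist.} Define $n=1_{I_v}-\sum_i1_{I_{iv}}$ on $\Sigma_v$ for $v\in S$, and extend $n$ by the rule $n(\sigma)+n(\bar\sigma)=1-r$. Let $N$ be the Hodge structure of rank one over $K$ with $N_\sigma$ of type $(n(\sigma),n(\bar\sigma))$. It is polarizable, and lies in the category generated by abelian varieties of CM-type. Its reduction has weight $1-r$ and slope $d^{-1}\sum_{\sigma\in\Sigma_v}n(\sigma)=c_v/d$ at $v$ (Milne 2001, A.8), and so corresponds to $\chi$.

Consider $V_1\otimes_K\cdots\otimes_KV_r\otimes_KN$. Let $\sigma\in\Sigma_v$ with $v\in S$. If $\sigma$ lies in no $J_{iv}$, the first Hodge index of the $\sigma$-part is $1_{I_v}(\sigma)$. If it lies in some $J_{iv}$, then it lies in only one and not in $I_v$, so the index is $0$ or $1$. Thus this polarizable Hodge structure is of type $\{(1,0),(0,1)\}$. It is therefore isomorphic to $H^1(\tilde B(\C),\Q)$ for an abelian variety $\tilde B$, which we regard as defined over a finite extension of $W(k)[1/p]$.

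\emph{Reduction.} The isomorphism and its inverse are Hodge classes, so they are fixed by an open subgroup of the Galois group. By the N\'eron--Ogg--Shafarevich criterion, $\tilde B$ has potential good reduction, say $B_k$. The specialized isomorphism is a Tate class by 2.1, so the same criterion shows that $B_k$ extends to an abelian scheme $B$ over $O$. By 2.2 the isomorphism is horizontal, and hence $B$ has constant Newton polygon. It is thus an isomorphism in $\sM$, which proves (b).

For (a), construct $\tilde B_1$ as above with $r=1$ and $\chi=1$. The top exterior power of $V_1$ over $K$ has rank one, so it is a Hodge structure of the same kind as $N$, and its reduction is constant.
\end{proof}

\begin{corollary}
Let $X$ and $Y$ be twisted blocks.

\textup{(a)} The dual $X^\vee$ is a twisted block.

\textup{(b)} If $\delta_w(X)+\delta_w(Y)\le1$ for all $w$, then $X\otimes Y$ is a sum of twisted blocks.

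\textup{(c)} For $\Gamma=\cG$ or $\cG_\ell$, the module $X$ is irreducible under $\Gamma$, and every $\Gamma$-homomorphism $X\to Y$ is an $\cH$-homomorphism.
\end{corollary}

\begin{proof}
For (a), use a polarization. For (b), centre the slopes as in A.1 and apply 2.3(b).

For (c), the $\Gamma$-module $\omega(h^1B)$ is semisimple, and its commutant is spanned by $\End^0(B)$. This is (D2) for $\cG$, and the theorem of Zarhin and Mori for $\cG_\ell$ (Moret-Bailly 1985, XII.2.5; Zarhin 2014). So (c) holds for blocks. In general, twist so that $Y$ is a block. A nonzero $\Gamma$-homomorphism $X\to Y$ is an isomorphism, so $X$ has the same weight and slopes as $Y$. Then $X$ is a block by 2.3(b).
\end{proof}

\subsection*{Comparison of the groups}
In this subsection $A\in\cS$ is nonzero and of width at most $\frac12$. Let $G$, $G_\ell$ and $H$ be the images of $\cG$, $\cG_\ell$ and $\cH$ in $\GL(\omega(h^1A))$. All three are reductive, and the first two are connected.

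\begin{proposition}
Over $\Ql$, the group $G_\ell$ is the identity component $H^\circ$ of $H$.
\end{proposition}

\begin{proof}
Let $X_1,\dots,X_r$ be the blocks of $A$, so that $H\subset\prod\GL(X_i)$. By 2.4(a,b), $\bigoplus_i\End(X_i)$ is a sum of twisted blocks. By 2.4(c), its $G_\ell$-submodule $\Lie G_\ell$ is stable under $H$. Hence $G_\ell$ is normal in $H$, and $H^\circ$ is generated by $G_\ell$ and the connected centralizer of $G_\ell$.

That centralizer acts on each $X_i$ by scalars. So $H^\circ$ and $G_\ell$ have the same derived group, and this is the identity component of the kernel of $(\det X_i)_i$ on either of them. By 2.3(a), they also have the same image under $(\det X_i)_i$, namely the image of $P$.
\end{proof}

It remains to show that $H$ is connected. For this we need more abelian varieties than tensor products provide. Let $\tilde G$ be the simply connected cover of $G^{\mathrm{ad}}$.

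\begin{lemma}
The homomorphism $\cG\to G^{\mathrm{ad}}$ lifts to $\tilde G$.
\end{lemma}

\begin{proof}
The map $P\to G^{\mathrm{ad}}$ is trivial on the weight cocharacter. The characters of $P$ of weight zero form a $\Q$-vector space, so this map lifts uniquely to $\tilde G$. Each representation $U$ of $\tilde G$ thereby becomes a motive $U_0$ with coefficients in $\Qa$, with an action of the Lie algebra object $\fg_0$, where $\fg=\Lie\tilde G$.

Now $\fg$ is already a Lie algebra object of $\sC\otimes\Qa$, so $\fu$ acts on $D(\fg_0)$ by nilpotent derivations. These are inner, and the action is given by a homomorphism $\fu\to D(\fg_0)$ whose image consists of nilpotent elements. Through it, $\fu$ acts nilpotently on each $D(U_0)$. This defines a tensor functor from the representations of $\tilde G$ to $\sC\otimes\Qa$ that takes the given value on $\fg$.
\end{proof}

The resulting map $\cG\to\tilde G\times P$ is surjective, because both projections are surjective, $\tilde G$ is perfect, and $P$ is commutative. By (D1), each block of $A$ is isomorphic as a $\cG$-module to $U\otimes\chi$, with $U$ an irreducible representation of $\tilde G$ and $\chi$ a character of $P$.

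\begin{lemma}
Let $U$ be an irreducible representation of $\tilde G$ with $\delta_w(U)\le1$ for all $w$. Then $U$ is the restriction to $\cG$ of a twisted block.
\end{lemma}

\begin{proof}
Choose $\chi$ centring the slopes of $U$. Then $U\otimes\chi$ is defined over a number field, and we let $X$ be the underlying object of $\sC$. Its special fibre is $h^1(B_0)$ for some $B_0$, by (M1). By (D3) and 2.4(c), it suffices to find a form on $X$ that specializes to a polarization of $B_0$.

We use the pair $(\omega_\infty,\alpha)$ of (M3). For $Y$ in $\sC$, conjugation by $\alpha$ defines a real structure on the connected group $G_Y$ of the category generated by $Y$ and $\Q(1)$. Let $G_Y^1$ be the identity component of the kernel of its action on $\Q(1)$. If $Y=h^1(B)$ with $B\in\cS$, then $G^1_Y(\mathbb R)$ preserves a positive definite hermitian form, and so is compact.

Each irreducible constituent $X'$ of $X\otimes\Qa$ is a Galois conjugate of $U\otimes\chi$. Hence $X'\otimes X'^\vee$ lies in the category generated by $h^1A$, and $\det X'$ is constant. Take $Y=h^1(A\times A')$, where $A'$ is a constant abelian variety whose category contains these determinants. Then $G_{X\oplus Y}\to G_Y$ has finite kernel, so $G^1_{X\oplus Y}(\mathbb R)$ is compact.

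Average a polarization of $B_0$ over this compact group. The result is an alternating form $\psi$ that commutes with $\alpha$ and has $\psi(x,\alpha x)>0$ for $x\ne0$. It is equivariant under $G_{X\oplus Y}$, because that group is generated by $G^1_{X\oplus Y}$ and the weight cocharacter. Thus $\psi\in\Hom_\sC(X\otimes X,\Q(-1))\otimes\mathbb R$. Any rational alternating form close to $\psi$ has the required property.
\end{proof}

\begin{proposition}
We have $G=H$. In particular, $H$ is connected.
\end{proposition}

\begin{proof}
Let $h$ be a point of $\cH$ in an algebraically closed extension of $\Qa$. By 2.7 and 2.4(c), the action of $\cG$ on each $U$ as in 2.7 extends uniquely to an action of $\cH$ making $U$ a twisted block. Let $h_U$ be the action of $h$.

These operators satisfy the hypotheses of Lemma B.1, for the slope cocharacters of $P\to\tilde G$. Compatibility with duals and tensor products follows from 2.4. Also $\det h_U=1$, because $\det U$ is a character of $P$ by 2.3(a), and $P$ acts on $U$ through $\tilde G$. So there is a point $g$ of $\tilde G$ that acts as $h_U$ whenever $\delta_w(U)\le\frac12$ for all $w$.

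Let $\bar h$ be the image of $h$ in $P$. On each block $U\otimes\chi$ of $A$, the point $h$ acts as $(g,\bar h)\in\tilde G\times P$ does. Since $\cG\to\tilde G\times P$ is surjective, the image of $h$ in $H$ lies in $G$.
\end{proof}

\subsection*{Proofs of 1.1, 1.2, 1.3 and 1.4(a)}
Spread $A$ out over a smooth connected variety $T$ over $\F$ on which the Newton polygon is constant, and let $x$ be a closed point. Sending local parameters at $x$ to algebraically independent elements of $t\F[[t]]$ embeds $\mathcal O_{T,x}$ in $\F[[t]]$. This embedding extends to an isomorphism of $k$ with an algebraic closure of $\F((t))$. We may therefore suppose that $A\in\cS$.

By 2.5 and 2.8, $G_\ell=H$ over $\Ql$, and so $\cR'(A)$ spans $\mathcal T_\ell(A)$. On the other hand, the almost algebraic classes, tensored with $\Q_\ell$, inject into $\mathcal T_\ell(A)$: specialize finitely many of them at a common closed point and apply (M1). In view of 2.1, the spaces $\cR'(A)$ and $\cR(A)$ both equal the space of almost algebraic classes. This proves 1.1 and 1.3. The equality $G=H$ says that the horizontal classes are those in $\cR'(A)$, which proves 1.4(a).

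If the Hodge conjecture holds for abelian varieties, then $\cR$ consists of algebraic classes. Cycles over $k$ specialize to cycles over the algebraic closure of a given field of definition, and averaging over the Galois group gives 1.2.

\subsection*{Proof of 1.4(b)}
Let $c$ be a rational number with $0<c\le\frac12$. Choose $K$ as in 2.3, with $d$ even and $dc\in\Z$, and fix a place $v\mid p$. By reducing suitable Hodge structures $N$, we obtain two polarized motives over $\F$ of rank one over $K$. The first, $L$, has weight $0$, and its slopes are $c$ at $v$, $-c$ at $\bar v$, and $0$ elsewhere. The second, $L'$, has weight $1$ and all slopes $\frac12$.

Let $\fe$ be the split Lie algebra of type $E_6$ over $\Q$, and let $V$ be a representation of dimension $27$, with its invariant cubic form. The coroot $\vartheta^\vee$ of the highest root defines gradations $\fe=\bigoplus\fe^i$ and $V=V^{-1}\oplus V^0\oplus V^1$. The $V^i$ have dimensions $6,15,6$, and $\fe^{1}$ and $\fe^{-1}$ generate $\fe$. Give $V$ a positive definite form for which the $V^i$ are orthogonal and $\fe$ is stable under transposition. Then the motive $Y_0=\bigoplus V^i\otimes L^i$ carries a cubic form and a positive hermitian form.

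Let $\Pi$ be a connected $p$-divisible group over $\F$ whose isocrystal is the $v$-part $D_v(L)$ of $D(L)$. A nonzero point of $\Pi(\F[[t]])$ defines an extension of $\Q_p/\Z_p$ by $\Pi$ that does not split up to isogeny over $O$. It gives a nonzero homomorphism $\eta\colon\fu\to D_v(L^{-1})$. Choose $x\in\fe^{-1}\otimes\Q_p$ with algebraically independent coordinates. Let $\fu$ act on $D_v(Y_0)$ through $x\otimes\eta$, on $D_{\bar v}(Y_0)$ by duality (that is, through $-x^t\otimes\eta$), and trivially at the other places.

This defines an object $Y$ of $\sC$ on which both forms are morphisms. By (D3), $Y\otimes_KL'=h^1(A)$ for some $A\in\cS$, of width at most $2c$. Identify $\omega(Y\otimes_K\Qa)$ with $V\otimes\Qa$. The Lie algebra of the image of $\cG$ in $\GL(V)$ is a graded subalgebra of $\fe\otimes\Qa$. Its $p$-adic extensions at $v$ and $\bar v$ contain $x$ and $x^t$ respectively. It therefore contains $\fe^{-1}$ and $\fe^1$, and the image is $E_6$.

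Now let $c>\frac14$. The cubic form is a linear combination of horizontal classes on $A^3\times A'$, with $A'$ constant. It suffices to show that it is not in the span of $\cR$, and by 2.1 we may assume that it is a Tate class. The image of $\cG_\ell$ in $\GL(V)$ then lies in $E_6$. By 2.4(c), $V$ is irreducible under it and is not self-dual. The proper connected subgroups of $E_6$ that are irreducible on $V$ are of type $A_2$, $G_2$ or $C_4$, and $V$ is self-dual for each of them (Liebeck and Seitz 2004). So the image is $E_6$.

Let $B$ be any abelian variety over $k$. The simply connected cover of the derived monodromy group of $A\times A'\times B$ has a factor $E$ mapping isomorphically onto this $E_6$, and $E$ acts on $H^1(B,\Ql)$ functorially in $B$. Take a closed point of a model at which $A$ has its generic Newton polygon. Let $\nu$ be the $E$-component of the slope cocharacter of its Frobenius at a place over $v$. On $V$, the weights of $\nu/c$ are those of $\vartheta^\vee$. Hence $\nu/c$ lies in the coroot lattice and has the length of a coroot, so it is conjugate to $\vartheta^\vee$.

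Since the slopes of $B$ lie in $[0,1]$ and $4c>1$, the weights of $\vartheta^\vee$ on $H^1(B)$ lie in $\{-1,0,1\}$. Thus $H^1(B)$ is a sum of copies of $1$, $V$ and $V^\vee$, and the action of $E$ extends canonically to $\SL(V)$. The extended action commutes with $f^*$ and $f_*$. It fixes all $E$-invariant bilinear forms, hence all divisor classes.

Finally, let $M$ be the Mumford--Tate group of a lift of $B$. By 2.1, $E$ maps to $M$. The simple factors $M_j$ of $M$ are classical. Each irreducible constituent of $H^1$ is a tensor product of representations of the $M_j$ that are trivial, standard, spin, or, in type $A$, exterior powers of the standard representation (Deligne 1979, 1.3).

Suppose that $E$ maps nontrivially to $M_j$. Then $\vartheta^\vee$ has at least six positive and six negative weights on the standard representation $N_j$. So it has a weight $\ge2$ on each spin representation, and on $\bigwedge^iN_j$ for $2\le i\le\dim N_j-2$. Hence $M_j$ acts on $H^1$ only through $N_j$ and $N_j^\vee$, and for the same reason no constituent involves two such factors. The action of $\SL(V)$ on $N_j$ preserves the determinant and the invariant bilinear form, if there is one, and so it factors through $M_j$. Therefore $\SL(V)$ acts on $H^1(B)$ through $M$, and it fixes the specializations of the Hodge classes.

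We have shown that $\SL(V)$ fixes all of $\cR$. It does not fix the cubic form. Taking $2c<\frac12+\varepsilon$ completes the proof.

\appendix

\section{Motives over $\F$ and their Deformations}

\subsection*{A.1. Motives over $\F$}
Let $\Qa$ be the algebraic closure of $\Q$ in $\C$. Let $\Mot$ be the category of motives generated by the abelian varieties over $\F$, for algebraic cycles modulo numerical equivalence. The Hodge conjecture holds for abelian varieties of CM-type (OpenAI 2026a). By Milne 1999b and 2002, this implies (M1)--(M3) below. Statement (M4) is proved in OpenAI 2026b.

\begin{itemize}
\item[(M1)] On abelian varieties over $\F$, numerical equivalence coincides with $\ell$-adic and with crystalline homological equivalence, and the algebraic classes form a $\Q$-structure on the Tate classes. The category $\Mot$ is semisimple and Tannakian, and its group is the Weil-number protorus $P$. Its objects of weight $1$ with slopes in $[0,1]$ are the $h^1(B_0)$, with $B_0$ an abelian variety.
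\item[(M2)] The algebraic classes are generated, by products, $f^*$ and $f_*$, from divisor classes and reductions of Hodge classes on abelian varieties of CM-type (Milne 1999b, Theorem 6.1).
\item[(M3)] The Hodge standard conjecture holds, and $\Mot$ is polarized. Hence (Deligne and Milne 1982, 5.20) there is a fibre functor $\omega_\infty$ over $\C$ with an antilinear tensor automorphism $\alpha$, equal to complex conjugation on $\omega_\infty(\Q(1))=\C$, with $\alpha^2=(-1)^n$ in weight $n$, and with the following property. An alternating form $\psi\colon h^1(B_0)^{\otimes2}\to\Q(-1)$ comes from a polarization if and only if $\psi(x,\alpha x)>0$ for all $x\ne0$.
\item[(M4)] Let $B$ be an abelian variety over $\Qa$ with good reduction at a $p$-adic place. The specializations of a Hodge class on $B$, in $\ell$-adic cohomology for all $\ell\neq p$ and in crystalline cohomology, are the classes of a single algebraic cycle with coefficients in $\Q$.
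\end{itemize}

We fix a fibre functor $\omega$ on $\Mot$ over $\Qa$, and we write $D$ for the crystalline realization.

A character $\chi$ of $P$ is determined by its slope function $s_\chi$ on the $p$-adic places $w$ of $\Qa$. The functions that occur are the $\Q$-valued functions that factor through a CM-field and for which $s(w)+s(\bar w)$ is a constant integer, the weight of $\chi$ (Milne 2001, A.6).

The \emph{slopes} at $w$ of a representation $X$ of $P$ are the numbers $s_\chi(w)$ for the characters $\chi$ occurring in $X$. Let $\delta_w(X)=\max_w-\min_w$ be the difference between the largest and the smallest. It is additive in tensor products, and is unchanged by duality and twisting.

Suppose that $X$ has pure weight $m$ and that $\delta_w(X)\le1$ for all $w$. Then $\frac12(1-\max_w-\min_w)$ is the slope function of a character $\chi$ of weight $1-m$, and $X\otimes\chi$ has weight $1$ and slopes in $[0,1]$. We say that $\chi$ \emph{centres the slopes} of $X$.

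\subsection*{A.2. Deformations}
For each finite extension $\F[[t']]$ of $\F[[t]]$ in $O$, consider the $F$-isocrystals over $\F[[t']]$ that are successive extensions of constant ones. These are exactly the $F$-isocrystals with constant Newton polygon (Katz 1979, 2.6, 2.7). Let $\sF$ be the direct limit of these categories.

The category $\sF$ is Tannakian over $\Q_p$. Passage to the special fibre is a tensor functor from $\sF$ to the category of isocrystals over $\F$, and the constant objects give a section of it. Hence (Deligne 1990, \S8) $\sF$ is the category of representations of an affine group scheme in the category of isocrystals. That group is pro-unipotent, because every object is a successive extension of constant ones. Let $\fu$ be its Lie algebra. An object of $\sF$ is then an isocrystal over $\F$ with a continuous nilpotent action of $\fu$.

Let $\sC$ be the category of pairs $X=(X_0,\xi)$, where $X_0$ is in $\Mot$ and $\xi$ is such an action on $D(X_0)$. It is Tannakian over $\Q$, with fibre functor $X\mapsto\omega(X_0)$ and group $\cG$. The objects with $\xi=0$ are called \emph{constant}. Each $B\in\cS$ defines an object $h^1(B)$, and the morphisms $1\to h^{2r}(B)(r)$ are the horizontal classes.

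\begin{itemize}
\item[(D1)] The group $\cG$ is connected, and its characters are those of $P$.
\item[(D2)] The functor $h^1$ is fully faithful on $\cS$ up to isogeny, and $h^1(B)$ is semisimple.
\item[(D3)] Suppose that $X_0=h^1(B_0)$, and that some morphism $X\otimes X\to\Q(-1)$ specializes to a polarization. Then $X=h^1(B)$ for some $B\in\cS$.
\end{itemize}

For (D1), an object with finite group has trivial special fibre, because $P$ is connected, and has $\xi=0$ by unipotence. Likewise $\xi=0$ on objects of rank one.

For the other two statements, we use the equivalence between $p$-divisible groups and Dieudonn\'e crystals over $\F[[t']]$ (de Jong 1995). With the Serre--Tate theorem and Grothendieck's existence theorem, it gives the full faithfulness in (D2). A polarization is nondegenerate on every subobject of $h^1(B_0)$, which gives the semisimplicity.

In (D3), the $F$-isocrystal of $X$ contains a Dieudonn\'e crystal. To see this, choose Dieudonn\'e lattices in its constant graded pieces, lift their bases, and multiply the bases of the successive pieces by rapidly increasing powers of $p$. The Serre--Tate theorem then gives a formal abelian scheme. A multiple of the polarization lifts to it, and so it is algebraic.

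\section{A Lemma on Semisimple Groups}

Let $G$ be a simply connected semisimple group over an algebraically closed field of characteristic zero, and let $(\nu_w)$ be a family of rational cocharacters of $G$. For a representation $U$, let $\delta_w(U)$ be the difference between the largest and smallest weights of $\nu_w$ on $U$. Call $U$ \emph{small} if it is irreducible and $\delta_w(U)\le\frac12$ for all $w$.

\begin{lemma}
Suppose given a linear automorphism $h_U$ of each irreducible $U$ with all $\delta_w(U)\le1$, functorial in $U$, such that
\begin{enumerate}
\item[(i)] $\det h_U=1$, and $h_{U^\vee}$ is the contragredient of $h_U$;
\item[(ii)] if $U$ and $U'$ are small and $U''$ is irreducible, then every $G$-homomorphism $U''\to U\otimes U'$ intertwines $h_{U''}$ with $h_U\otimes h_{U'}$.
\end{enumerate}
Then some $g\in G$ acts as $h_U$ on every small $U$.
\end{lemma}

\begin{proof}
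A small representation is a tensor product of small representations of the simple factors of $G$. By (ii), we may therefore suppose that $G$ is simple and has a nontrivial small representation. We may also take each $\nu_w$ to be dominant. The representation $U_\lambda$ of highest weight $\lambda$ then has
\[
\delta_w(U_\lambda)=\langle\lambda+\lambda^*,\nu_w\rangle,
\]
where $\lambda^*$ is the highest weight of the dual. Thus a dominant weight below a small weight is small.

Let $\vartheta$ be the highest root. For $\lambda\ne0$, the adjoint representation $\fg$ occurs in $U_\lambda\otimes U_\lambda^\vee$, so $\lambda+\lambda^*\ge\vartheta$. In types $A$ and $C$ the standard representation has $\lambda+\lambda^*=\vartheta$, and it is therefore small.

\emph{Step 1.} For each nontrivial small $U$, conjugation by $h_U$ preserves $\fg\subset\End(U)$ and induces $h_\fg$ on it. So $h_\fg$ is an automorphism of the Lie algebra that fixes the isomorphism class of every small representation. We claim that it is inner. Only types $A$, $D$ and $E_6$ need attention.

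In types $D$ and $E_6$, a nonzero small weight dominates either a minuscule weight or $\vartheta$. In the latter case the first fundamental weight $\varpi_1$ is small, because $\varpi_1+\varpi_1^*\le2\vartheta$. So in all three types some minuscule $U$ is small, and in type $A$ we take it to be the standard one. If no outer automorphism fixes $U$, the claim follows. Otherwise $G$ acts on $U$ through the full group $\mathrm{SO}(U)$, and $h_U\in\mathrm{SO}(U)$ by (i).

After multiplying by an element of $G$, we may suppose that $h_\fg=1$. Then $h_U$ is a scalar $c(U)$ for each small $U$. On each constituent of a product $U\otimes U'$ of small representations, $h$ is the scalar $c(U)c(U')$.

\emph{Step 2.} Suppose that $G$ is not simply laced, and let $U_s$ be the representation whose highest weight is a short root. We claim that $h=1$ on $U_s$ whenever it occurs in such a product. In types $B$ and $G_2$, it is self-dual of odd dimension, and (i) applies. In type $C$, it occurs in $U\otimes U^\vee$ for the standard $U$. In type $F_4$, it is small, its highest weight being the least nonzero dominant weight, and it occurs in its own tensor square.

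Now let $\mu<\lambda$ be dominant with $\lambda$ small. They are joined by a chain of dominant weights whose successive differences are roots (Stembridge 1998). When $\lambda-\mu$ is a root, $U_\lambda\otimes U_\mu^\vee$ contains the irreducible representation with extremal weight $\lambda-\mu$ (Parthasarathy, Ranga Rao and Varadarajan 1967), which is $\fg$ or $U_s$. Hence $c(U_\lambda)=c(U_\mu)$. It follows that $c$ is determined by its values on the small minuscule representations.

\emph{Step 3.} It remains to check that these values come from an element of the centre of $G$.
\begin{itemize}
\item[--] Type $A_{n-1}$. Let $U$ be the standard representation, so that $c(U)^n=1$. If $\bigwedge^jU$ is small and $j\le n/2$, then so is $\bigwedge^iU$ for $i\le j$. By (ii), $c(\bigwedge^jU)=c(U)^j$. The case $j>n/2$ follows by duality.
\item[--] Types $B$, $C$, $E_7$. The minuscule representation is self-dual, so $c=\pm1$ on it.
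\item[--] Type $E_6$. For $U$ minuscule, $U^\vee$ occurs in $U\otimes U$, so $c(U)^3=1$.
\item[--] Type $D_n$, $n$ even. The three minuscule representations are self-dual, so $c=\pm1$ on those that are small. If all three are small, the product of the signs is $1$, because each occurs in the tensor product of the other two.
\item[--] Type $D_n$, $n$ odd. The half-spin representations $S^{\pm}$ are dual to each other. If they are small, then $h$ acts on the vector representation, which occurs in $S^+\otimes S^+$, as $c(S^+)^2$, and self-duality gives $c(S^+)^4=1$. Otherwise only the vector representation can be small, and $c=\pm1$ on it.
\end{itemize}
In the remaining types there are no minuscule representations.
\end{proof}

\bigskip
\centerline{\textbf{Bibliography.}}
\medskip

Broe, M., and Jiang, R., The Tate conjecture for abelian fourfolds, arXiv:2611.30237, \textbf{2026}.

B\"ultel, O., Construction of abelian varieties with given monodromy, Geom. Funct. Anal. 15, 634--696, \textbf{2005}.

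Deligne, P., Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques, Proc. Sympos. Pure Math. 33, Part 2, 247--289, \textbf{1979}.

Deligne, P., Hodge cycles on abelian varieties, Lecture Notes in Math. 900, 9--100, \textbf{1982}.

Deligne, P., Cat\'egories tannakiennes, The Grothendieck Festschrift II, 111--195, \textbf{1990}.

Deligne, P., and Milne, J.S., Tannakian categories, Lecture Notes in Math. 900, 101--228, \textbf{1982}.

van Geemen, B., Half twists of Hodge structures of CM-type, J. Math. Soc. Japan 53, 813--833, \textbf{2001}.

Jannsen, U., Motives, numerical equivalence, and semi-simplicity, Invent. Math. 107, 447--452, \textbf{1992}.

Jiang, R., $p$-adic monodromy and mod $p$ unlikely intersections, II, preprint, \textbf{2025}.

de Jong, A.J., Crystalline Dieudonn\'e module theory via formal and rigid geometry, Publ. Math. IHES 82, 5--96, \textbf{1995}.

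de Jong, A.J., Smoothness, semi-stability and alterations, Publ. Math. IHES 83, 51--93, \textbf{1996}.

Katz, N., Slope filtration of $F$-crystals, Ast\'erisque 63, 113--163, \textbf{1979}.

Kisin, M., Madapusi Pera, K., and Shin, S.W., Honda--Tate theory for Shimura varieties, Duke Math. J. 171, 1559--1614, \textbf{2022}.

Kleiman, S., Algebraic cycles and the Weil conjectures, Dix Expos\'es sur la Cohomologie des Sch\'emas, 359--386, \textbf{1968}.

Kottwitz, R., Points on some Shimura varieties over finite fields, J. Amer. Math. Soc. 5, 373--444, \textbf{1992}.

Liebeck, M., and Seitz, G., Subgroups of exceptional algebraic groups which are irreducible on an adjoint or minimal module, J. Group Theory 7, 347--372, \textbf{2004}.

Markman, E., Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds, arXiv:2502.03415, \textbf{2025}.

Milne, J.S., Lefschetz classes on abelian varieties, Duke Math. J. 96, 639--675, \textbf{1999a}.

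Milne, J.S., Lefschetz motives and the Tate conjecture, Compositio Math. 117, 45--76, \textbf{1999b}.

Milne, J.S., The Tate conjecture for certain abelian varieties over finite fields, Acta Arith. 100, 135--166 (arXiv:math/9911218), \textbf{2001}.

Milne, J.S., Polarizations and Grothendieck's standard conjectures, Ann. of Math. 155, 599--610, \textbf{2002}.

Milne, J.S., On the Hodge, Tate, and standard conjectures for abelian varieties, arXiv:2612.32557, \textbf{2026}.

Moonen, B., Serre--Tate theory for moduli spaces of PEL type, Ann. Sci. \'Ecole Norm. Sup. 37, 223--269, \textbf{2004}.

Moret-Bailly, L., Pinceaux de vari\'et\'es ab\'eliennes, Ast\'erisque 129, \textbf{1985}.

Morrow, M., A variational Tate conjecture in crystalline cohomology, J. Eur. Math. Soc. 21, 3467--3511, \textbf{2019}.

OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint, github.com/openai/math, \textbf{2026a}.

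OpenAI, Milne's rationality conjecture for abelian varieties, preprint, github.com/openai/math, \textbf{2026b}.

Parthasarathy, K.R., Ranga Rao, R., and Varadarajan, V.S., Representations of complex semi-simple Lie groups and Lie algebras, Ann. of Math. 85, 383--429, \textbf{1967}.

Stembridge, J., The partial order of dominant weights, Adv. Math. 136, 340--364, \textbf{1998}.

Tate, J., Conjectures on algebraic cycles in $l$-adic cohomology, Proc. Sympos. Pure Math. 55, Part 1, 71--83, \textbf{1994}.

Zarhin, Yu.G., Abelian varieties over fields of finite characteristic, Cent. Eur. J. Math. 12, 659--674, \textbf{2014}.

\end{document}
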